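\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\1{\mathbf 1}
\newcommand\ii{\infty}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\fref{f_{\rm ref}}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\hat{\widehat}
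\DeclareMathOperator{\Div}{div}

\title[Landau damping in the energy space]{Landau damping in the energy space for spherical plasmas at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Vlasov equation in $\R^3$ around a homogeneous Maxwell, Fermi--Dirac or Bose--Einstein equilibrium, with the Coulomb interaction or a defocusing short range one. We prove that every spherically symmetric solution of bounded relative free energy, however large, relaxes: its force field approaches the set of fields of stationary states. Below a positive energy threshold, the field tends to zero and the solution converges locally to the equilibrium. No regularity is assumed. In particular, nonlinear Landau damping holds in spherical symmetry for the Vlasov--Poisson system around the Maxwellian on the whole space.
\end{abstract}

\maketitle
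\tableofcontents

\section{Introduction}

This paper is about the large time behavior of an infinite collisionless gas which has received a perturbation of finite energy. The gas is described by a function $f(t,x,v)\ge0$ on $\R_+\times\R^3\times\R^3$, solving the Vlasov equation
\begin{equation}\label{eq:vlasov}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
E=-\nabla w*\varrho_f,\qquad \varrho_f=\int_{\R^3}(f-\fref)\,dv.
\end{cases}
\end{equation}
Here $w$ is the pair potential and $\fref(v)=g(|v|^2/2)$ is a homogeneous thermal equilibrium. For $w(x)=1/(4\pi|x|)$ and a Gaussian $\fref$, this is the Vlasov--Poisson system for electrons in a neutralizing background, near the Maxwellian. This is the situation in which Landau~\cite{Landau} predicted that the field dies out without any dissipation.

The mass and the energy of the gas are infinite, but its free energy relative to $\fref$ makes sense. For smooth short range defocusing $w$, Lewin and Sabin~\cite{LS} showed that~\eqref{eq:vlasov} is globally well-posed for all data of finite relative entropy. They observed that their theorem gives the Lyapunov stability of $\fref$, and that it leaves open whether $f(t)$ converges weakly to $\fref$. The known proofs of such a convergence perturb the linearized equation and need data which are small in a regular, localized class. For the Maxwellian with the Coulomb interaction on $\R^3$, we know of no nonlinear damping result, even for small, smooth and symmetric data.

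We settle these questions for spherically symmetric solutions, in the relative energy space, for both kinds of interaction. \emph{Every} such solution relaxes, in the sense that its field approaches the set of stationary fields (Theorem~\ref{thm:relax}). If its free energy is smaller than a positive threshold, the field tends to zero and $f(t)$ converges locally to $\fref$ (Theorem~\ref{thm:damping}).

The proof never linearizes the equation. The fast particles in the tail of $\fref$ cross the perturbed region almost on straight lines. If the field keeps varying in time, they exchange energy with it, and they carry some relative entropy to or from infinity. Only a finite amount of relative entropy is available, so this cannot go on forever. The main difficulty is that the remote field is only known to be square integrable, and it could undo the exchange. We exclude this by showing that it cannot keep a beam of particles concentrated.

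\medskip

Section~\ref{sec:results} contains the statements and a comparison with earlier work. In Section~\ref{sec:fields} we derive the bounds on the field which follow from the free energy. Section~\ref{sec:escape} controls outgoing particles over infinite times. In Section~\ref{sec:fast} we use fast particles to prove that limiting fields do not depend on time. Section~\ref{sec:stationary} deals with stationary states and ends the proofs. Solutions are constructed in Appendix~\ref{app:existence}.

\section{Main results}\label{sec:results}

\subsection{Relative entropies}

We use the three families of equilibria of~\cite{LS}, with a different normalization of the velocity and of the density. Let
$$g(e)=\frac1{\exp(\beta(e-\mu))+\vartheta},\qquad \fref(v)=g(|v|^2/2),$$
where $\beta>0$ and $\vartheta=0,1,-1$ for the Maxwell, Fermi--Dirac and Bose--Einstein distributions. The chemical potential $\mu$ is such that $0<g\le1$ on $[0,\ii)$. Let $S$ be the continuous concave function on $[0,1]$ with $S(0)=0$ and $S'(y)=\mu+\beta^{-1}\log(1/y-\vartheta)$, so that $S'(g(e))=e$. Set
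$$\eta(y,y_0)=S(y_0)+S'(y_0)(y-y_0)-S(y)\ge0.$$
The relative entropy of a function $0\le f\le1$ on $\R^6$ is
$$\cH(f)=\int_{\R^3}\eta_f(x)\,dx,\qquad \eta_f(x)=\int_{\R^3}\eta\big(f(x,v),\fref(v)\big)\,dv.$$
When it is finite, $\varrho_f\in L^2+L^{5/3}$ (Lemma~\ref{lem:moments}).

We write $\hat w(k)=\int w(x)e^{-ik\cdot x}dx$ and always assume one of the following:
\begin{enumerate}
\item[(C)] $w(x)=1/(4\pi|x|)$;
\item[(S)] $w\in L^1(\R^3)$ is real and radial, $\hat w\ge0$, and $\Delta w$ is a finite measure.
\end{enumerate}
Case (S) contains the Yukawa potential and the radial defocusing potentials of~\cite{LS}. In both cases $\nu:=-\Delta w$ is a finite measure. The relative free energy is
$$\boxed{\cF(f)=\cH(f)+\frac12D(\varrho_f),\qquad D(\varrho)=\frac1{(2\pi)^3}\int_{\R^3}\hat w(k)|\hat\varrho(k)|^2\,dk.}$$

\begin{definition}[Spherical energy space]
The space $\cK$ consists of the functions $0\le f\le1$ such that $\cF(f)<\ii$ and $f(Rx,Rv)=f(x,v)$ for all $R\in O(3)$.
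\end{definition}

For $f\in\cK$, the field $E_f$ is defined by $\hat{E_f}=-ik\,\hat w\,\hat{\varrho_f}$. Since $0\le|k|^2\hat w\le\|\nu\|$, we have
\begin{equation}\label{eq:E-L2}
\|E_f\|_{L^2}^2\le\|\nu\|\,D(\varrho_f).
\end{equation}
The field is radial. With $r=|x|$, we write $E_f(x)=E_f(r)x/r$ and $V_f(r)=\int_r^\ii E_f(s)\,ds$. We also use the radial velocity $u=x\cdot v/r$ and the angular momentum $\ell=|x\wedge v|$.

\subsection{Solutions in the energy space}

\begin{definition}[Solutions and stationary states]\label{def:solution}
A \emph{solution} is a map $t\in[0,\ii)\mapsto f(t)\in\cK$, weakly-$*$ continuous in $L^\ii$, which satisfies~\eqref{eq:vlasov} in the sense of distributions with $E(t)=E_{f(t)}$, and for which
$$K:=\sup_{t\ge0}\cF(f(t))<\ii.$$
A \emph{stationary state} is a solution which does not depend on $t$.
\end{definition}

\begin{proposition}[Existence]\label{prop:existence}
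For every $f_0\in\cK$ there is a solution with $f(0)=f_0$ and $K=\cF(f_0)$.
\end{proposition}

Our theorems apply to all solutions, so uniqueness plays no role. To a radial potential $V$ vanishing at infinity we associate the open set
\begin{equation}\label{eq:U}
\cU_V=\Big\{(x,v):\ \ell\neq0,\quad \frac{|v|^2}2+V(r)>V(r')+\frac{\ell^2}{2r'^2}\ \text{ for all } r'\in[r,\ii]\Big\}.
\end{equation}
These are the points of phase space which no barrier separates from infinity. For $V=0$ its complement has measure zero.

\subsection{Statement of the main results}

\subsubsection{Relaxation of large solutions}

\begin{theorem}[Relaxation to stationary states]\label{thm:relax}
Assume \textup{(C)} or \textup{(S)} and let $f$ be a solution. Every sequence $t_n\to\ii$ has a subsequence along which, for some stationary state $\phi$ with $\cF(\phi)\le K$:
\begin{enumerate}
\item $E(t_n+t)\to E_\phi$ in $L^p(\R^3)$ for all $2<p<15/4$, uniformly for $t$ in compact sets;
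\item $f(t_n)\to\phi$ in $L^1_{\rm loc}(\cU_{V_\phi})$, and $\phi=g(|v|^2/2+V_\phi)$ on $\cU_{V_\phi}$.
\end{enumerate}
In particular, for these values of $p$,
$$\lim_{t\to\ii}\ \inf\big\{\|E(t)-E_\phi\|_{L^p}:\ \phi\text{ stationary},\ \cF(\phi)\le K\big\}=0.$$
\end{theorem}

For instance, a solution which is periodic in time has a time-independent field, whatever its amplitude.

\subsubsection{Landau damping}

Let
$$K_*=\inf\big\{\cF(\phi):\ \phi\text{ stationary},\ \phi\neq\fref\big\},\qquad \inf\emptyset=+\ii.$$

\begin{theorem}[Landau damping in the energy space]\label{thm:damping}
Assume \textup{(C)} or \textup{(S)}. Then $K_*>0$. Every solution with $K<K_*$ satisfies
$$\lim_{t\to\ii}\|E(t)\|_{L^p(\R^3)}=0,\qquad \lim_{t\to\ii}\int_{|x|\le R}\int_{\R^3}|f(t,x,v)-\fref(v)|\,dv\,dx=0,$$
for all $2<p<15/4$ and all $R>0$.
\end{theorem}

By its definition, $K_*$ cannot be replaced by a larger number. The data may be discontinuous and may differ from $\fref$ by a quantity of order one on a set of small measure.

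\begin{remark}[The solutions of Lewin and Sabin]
Let $w\in W^{2,1}\cap W^{2,\ii}$ be radial with $\hat w\ge0$. By the uniqueness theorem in~\cite[Sec.~2.4.2]{LS}, the solution constructed there from a spherically symmetric datum is the one of Proposition~\ref{prop:existence}. In case (S) we have $\cF\lesssim\cH+\cH^{6/5}$. Hence Theorem~\ref{thm:damping} gives the convergence left open in~\cite{LS} for all spherically symmetric data of small relative entropy.
\hfill$\diamond$\end{remark}

\begin{remark}[What is not proved]
Spherical symmetry is essential in Lemma~\ref{lem:field} and Proposition~\ref{prop:escape}, and the problem without symmetry remains open. We obtain no rate, and no decay of $\|E(t)\|_{L^2}$. We do not decide whether $K_*$ is finite, nor whether $\phi$ in Theorem~\ref{thm:relax} can depend on the sequence.
\hfill$\diamond$\end{remark}

The proof has four steps.
\begin{enumerate}
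\item The remote field changes very little the velocity of most particles in an outgoing beam (Proposition~\ref{prop:escape}).
\item Particles which cross a bounded region at late times arrive and leave in equilibrium, hence with the same kinetic energy (Lemma~\ref{lem:late}).
\item For fast particles, the gain of energy determines the time derivative of an Abel transform of the field. Limiting fields are therefore static (Proposition~\ref{prop:static}).
\item A stationary state of small energy traps too few particles to sustain its own field (Proposition~\ref{prop:gap}).
\end{enumerate}

Let us compare with earlier work. On the torus, nonlinear Landau damping was proved for small analytic or Gevrey perturbations in~\cite{MV,BMM16}. It fails at low regularity because of the Bernstein--Greene--Kruskal waves~\cite{BGK,LZ}. On $\R^3$ with screened interactions, it holds for small localized data of finite regularity~\cite{BMM18,HNR1,HNX}. See~\cite{Smith} for the link with the Hartree equation, and~\cite{WXX} for two large species with a small net charge.

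The unscreened case is harder, because long plasma waves are very weakly damped. Its linear theory is in~\cite{GS,HNR2,BMM22}. Nonlinear stability is known for small regular perturbations of the Poisson equilibrium~\cite{IPWW}, and for a relativistic model with compactly supported equilibria~\cite{Nguyen}. The nonlinear problem on the whole space is described as open, or incomplete, in~\cite{BHS,BGLN}. Global solutions with a compactly supported background were studied in~\cite{Schaeffer,Pankavich}. That large perturbations settle to trapped-particle equilibria has been expected since~\cite{ONeil}; we know of no earlier theorem of this kind at positive density.

Several ideas come from elsewhere. The functional setting is that of~\cite{LS}. Showing that limiting solutions do not radiate and then classifying them is the strategy used for dispersive equations in~\cite{KK,Tao,DKM}. Recovering a potential from scattering at high velocity is the method of Enss and Weder~\cite{EW} and, in classical mechanics, of Novikov~\cite{Novikov}. The two-particle estimate in Section~\ref{sec:escape} is a Lagrangian form of Bony's functional~\cite{Bony}.

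\section{Fields and characteristics}\label{sec:fields}

\subsection{Bounds from the free energy}

In this subsection the constants depend only on $g$ and $w$.

\begin{lemma}[Moments]\label{lem:moments}
Let $0\le f\le1$ and $h=f-\fref$. For almost every $x$ and all $R\ge1$,
\begin{align*}
\int h^2\,dv&\lesssim\eta_f,& \int|h|\,dv&\lesssim\eta_f^{1/2}+\eta_f^{3/5},\\
\int|v||h|\,dv&\lesssim\eta_f^{1/2}+\eta_f^{4/5},& \int_{|v|\ge R}|h|\,dv&\lesssim R^{-2}\big(\eta_f^{1/2}+\eta_f\big).
\end{align*}
The same holds if $\fref$ is replaced, in $h$ and $\eta_f$, by a smaller positive function.
\end{lemma}

\begin{proof}
Since $-S''(y)\ge1/(2\beta y)$, we have
$$2\beta\,\eta(y,y_0)\ge y\log(y/y_0)-y+y_0\ge(\sqrt y-\sqrt{y_0})^2\ge(y-y_0)^2/4.$$
This gives the first bound. Write $|h|=h_1+h_2$, where $h_1$ is the part on which $\log(f/\sqrt{\fref})\le2$. Then $h_1\lesssim\fref^{1/4}\eta(f,\fref)^{1/2}$, and its contributions are estimated by the Cauchy--Schwarz inequality. On the remaining set, $\log(f/\fref)-1\ge1+\frac12\log(1/\fref)\gtrsim1+|v|^2$. Hence $(1+|v|^2)h_2\lesssim\eta(f,\fref)$. As $h_2\le1$, for $m=0,1$ and all $P>0$,
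$$\int|v|^mh_2\,dv\lesssim P^{3+m}+P^{m-2}\eta_f,\qquad \int_{|v|\ge R}h_2\,dv\lesssim R^{-2}\eta_f.$$
We take $P=\eta_f^{1/5}$. Only the upper bound on $\fref$ has been used.
\end{proof}

Thus $\cH(f)$ controls $\varrho_f$ in $L^2+L^{5/3}$, and the current $j_f=\int vf\,dv$ in $L^2+L^{5/4}$.

\begin{lemma}[Radial fields]\label{lem:field}
Let $f\in\cK$ with $\cF(f)\le K$, and let $N=K^{1/2}+K^{3/5}$. Then $E_f\in W^{1,1}_{\rm loc}(\R^3)$, $\|E_f\|_{L^2}\lesssim N$ and
\begin{equation}\label{eq:pointwise}
|E_f(r)|\lesssim N\min(r^{-4/5},r^{-1}),\qquad |V_f(r)|\lesssim N\min(1,r^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The $L^2$ bound is~\eqref{eq:E-L2}. The function $q=\Div E_f=\nu*\varrho_f$ has norm $\lesssim N$ in $L^2+L^{5/3}$, and
\begin{equation}\label{eq:gauss}
r^2E_f(r)=\int_0^rq(s)s^2\,ds.
\end{equation}
For $r\le1$, H\"older's inequality bounds this by $CNr^{6/5}$. For $r\ge1$,
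$$r^2|E_f(r)|\le\int_r^{r+1}\big(|E_f|+|q|\big)s^2\,ds\lesssim N(r+r^{4/5}).$$
Next, $\int_r^\ii|E_f|\,ds\lesssim r^{-1/2}\|E_f\|_{L^2}$, and $\int_0^1|E_f|\,ds\lesssim N$. Finally, $|\nabla E_f|\lesssim|q|+|E_f|/r$ is locally integrable.
\end{proof}

By dominated convergence, radial fields which satisfy~\eqref{eq:pointwise} uniformly, are bounded in $L^2$ and converge pointwise also converge in $L^p(\R^3)$ for $2<p<15/4$.

\begin{lemma}[Weak limits]\label{lem:weak}
Let $f_n\in\cK$ with $\cF(f_n)\le K$ and $f_n\to f$ weakly-$*$ in $L^\ii$. Then $f\in\cK$, $\cF(f)\le K$, and $E_{f_n}\to E_f$ pointwise and in $L^p$ for $2<p<15/4$.
\end{lemma}

\begin{proof}
The functional $\cH$ is lower semi-continuous, since its integrand is non-negative and convex. By the last bound of Lemma~\ref{lem:moments}, $\varrho_{f_n}\to\varrho_f$ in the sense of distributions, hence weakly in $L^2+L^{5/3}$. On this space, $D$ is the supremum of the continuous non-negative quadratic forms obtained by replacing $\hat w$ with $\min(\hat w,m)\1(|k|\le m)$. It is therefore weakly lower semi-continuous. The convergence of the fields follows from~\eqref{eq:gauss}.
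\end{proof}

\subsection{Time dependence}

From now on $f$ is a solution, $V(t)=V_{f(t)}$, and constants may depend on $K$.

\begin{lemma}[Time derivative of the field]\label{lem:time}
The field $\partial_tE$ is bounded in $L^2+L^{5/4}$, uniformly in time. For $b_0>0$, $R\ge b_0$ and almost every $t$,
\begin{equation}\label{eq:dtE}
\int_R^\ii|\partial_tE(t,r)|\,dr\le C_{b_0}R^{-1/2},\qquad \partial_tV(t,R)=\int_R^\ii\partial_tE(t,r)\,dr.
\end{equation}
The function $E(t,r)$ is uniformly continuous on $[0,\ii)\times I$ for every compact interval $I\subset(0,\ii)$.
\end{lemma}

\begin{proof}
Test~\eqref{eq:vlasov} against $\psi(t,x)\chi(v/R)$, with $\chi$ a cut-off. The force term is $O(1/R)$, because $E\in L^{5/2}$ and $\int f\,dv\in L^{5/3}_{\rm loc}$. We get $\partial_t\varrho_f+\Div j_f=0$. So $\partial_tE+\nu*j_f$ is radial and divergence free on $\R^3$, and hence vanishes. This proves the first claim. H\"older's inequality on dyadic shells gives~\eqref{eq:dtE}. On $I$, the function $E(t,\cdot)$ is uniformly H\"older continuous by~\eqref{eq:gauss}, and it is Lipschitz in $t$ with values in $L^1(I)$. The last claim follows.
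\end{proof}

We use the following result of DiPerna and Lions~\cite[Thms.~II.2 and III.2]{DL}. Let $B(t,z)$ be a divergence free vector field such that, on bounded time intervals,
$$B\in L^1_tW^{1,1}_{{\rm loc},z},\qquad \frac{|B|}{1+|z|}\in L^1_tL^1_z+L^1_tL^\ii_z.$$
Then $B$ has a flow which preserves the Lebesgue measure and whose orbits are, for almost every initial point, absolutely continuous integral curves. Every bounded weak solution of the associated transport equation is constant along this flow.

The result applies to $B=(v,E)$, because
$$\iint\frac{|E|}{1+|v|}\,\1(|E|>1+|v|)\,dx\,dv\lesssim\|E\|_{L^3}^3.$$
We label particles by their initial state $z\in\R^6$ and denote by $X(t)=X(t;z)$ their position. For every $t\ge0$, the map $z\mapsto(X(t),\dot X(t))$ preserves the Lebesgue measure, and
\begin{equation}\label{eq:transport}
f(t,X(t),\dot X(t))=f_0(z)\quad\text{for almost every }z.
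\end{equation}
The angular momentum $\ell$ is constant along each trajectory. When $\ell\ne0$, the radius $r=|X|$ stays positive and
\begin{equation}\label{eq:newton}
\ddot r=E(t,r)+\frac{\ell^2}{r^3},\qquad \frac d{dt}\Big(\frac{|\dot X|^2}2+V(t,r)\Big)=\partial_tV(t,r).
\end{equation}
The chain rule is legitimate here: $E$ is continuous and, by Lemma~\ref{lem:time}, $\partial_tV$ is locally H\"older continuous in $r>0$, uniformly in $t$.

\section{Escape to infinity}\label{sec:escape}

The bound $|E|\lesssim1/r$ just fails to be integrable along an outgoing trajectory. The next result recovers integrability for most particles of a beam, in both directions of time.

Fix $t_0\ge T>0$ and a sign $\pm$. Let $I_+=[T,\ii)$ and $I_-=[T,t_0]$. For a label $z$, we put $r(t)=|X(t_0\pm t)|$ and
$$Z_\pm(z)=\int_{I_\pm}\big|E(t_0\pm t,r(t))\big|\,dt.$$

\begin{proposition}[Escape estimate]\label{prop:escape}
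Let $\lambda,\theta,\ell_0>0$ satisfy $8\theta\le\lambda$ and $10\ell_0^2\le\theta\lambda^3T^2$. Let $A$ be a set of labels of finite measure on which
$$0<\ell\le\ell_0,\qquad \dot r(T)\ge\frac\lambda2,\qquad \Big|\dot r(T)-\frac{r(T)}T\Big|\le\theta.$$
Then, with $C$ depending only on $\sup_t\|E(t)\|_{L^2}$,
\begin{equation}\label{eq:escape}
\int_A\min(\theta,Z_\pm)\,dz\le C\,\frac{\theta^{1/6}\,\ell_0^{2/3}\,|A|^{2/3}}{\lambda\,T^{1/6}}.
\end{equation}
If $z\in A$ and $Z_\pm(z)<\theta$, then $r(t)\ge3\lambda t/8$ on $I_\pm$.
\end{proposition}

\begin{proof}
\emph{Step 1: Stopping the trajectories.}
Let $\tau(z)$ be the first time at which the integral of $|E|$ from $T$ reaches $\theta$, or the end point of $I_\pm$ if there is no such time. By~\eqref{eq:newton} we have $\ddot r\ge-|E|$, so $\dot r\ge3\lambda/8$ on $[T,\tau)$. As $r(T)\ge3\lambda T/8$, we get $r(t)\ge3\lambda t/8$ there. This proves the last claim, and it gives
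$$\int_T^\tau\frac{\ell^2}{r^3}\,dt\le\frac{10\,\ell_0^2}{\lambda^3T^2}\le\theta.$$
Hence
\begin{equation}\label{eq:hubble}
\int_T^\tau|\ddot r|\,dt\le2\theta,\qquad \Big|\dot r(t)-\frac{r(t)}t\Big|\le4\theta\quad\text{on }[T,\tau).
\end{equation}
The second bound holds because $\dot r(t)$ and $r(t)/t$ are both within $2\theta$ of $\dot r(T)$.

\medskip
\noindent\emph{Step 2: Two particles.}
Let $\zeta_\epsilon$ be an even mollifier on $\R$, supported in $[-\epsilon/2,\epsilon/2]$, with $\epsilon\le\theta T$. Let $\delta_\epsilon=\zeta_\epsilon*\zeta_\epsilon$ and $\Sigma(y)=\int_0^y\delta_\epsilon$, so that $|\Sigma|\le1/2$. For $z,z'\in A$, put $y=r-r'$. We claim that
\begin{equation}\label{eq:pair}
\int_T^{\min(\tau,\tau')}\dot y^2\,\delta_\epsilon(y)\,dt\le11\,\theta.
\end{equation}
It suffices to integrate over a compact interval $[t_1,t_2]$ with $|y|\le\epsilon$ at both ends. There $|\dot y|\le9\theta$ by~\eqref{eq:hubble}. The integral equals $[\dot y\,\Sigma(y)]_{t_1}^{t_2}-\int_{t_1}^{t_2}\ddot y\,\Sigma(y)\,dt$, which is at most $9\theta+2\theta$.

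\medskip
\noindent\emph{Step 3: The beam spreads.}
Let $m(t,r,u)$ be the density of the image of the Lebesgue measure on $\{z\in A:\tau(z)>t\}$ under $z\mapsto(r(t),\dot r(t))$. After integrating out the angles, $dx\,dv$ becomes $8\pi^2\ell\,d\ell\,dr\,du$. The flow preserves this measure and $\ell$, so
$$0\le m\le\kappa:=4\pi^2\ell_0^2.$$
Let $n=\int m\,du$, and let $m_\epsilon$, $n_\epsilon$ be the convolutions with $\zeta_\epsilon$ in $r$. Integrating~\eqref{eq:pair} over $A\times A$, we find
$$\int dt\int dr\iint(u-u')^2m_\epsilon(t,r,u)\,m_\epsilon(t,r,u')\,du\,du'\le11\,\theta|A|^2.$$
Since $m_\epsilon\le\kappa$, we have $\int(u-u')^2m_\epsilon\,du\ge n_\epsilon^3/(12\kappa^2)$ for every $u'$. Letting $\epsilon\to0$ gives
\begin{equation}\label{eq:L4}
\iint n^4\,dr\,dt\le132\,\kappa^2\theta|A|^2.
\end{equation}

\medskip
\noindent\emph{Step 4: Conclusion.}
The left side of~\eqref{eq:escape} equals $\iint|E|\,n\,dr\,dt$. Consider the times in $[T_k,2T_k]\cap I_\pm$, with $T_k=2^kT$. On this strip $n$ is supported in $r\ge3\lambda T_k/8$, where
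$$\iint|E|^2\,dr\,dt\lesssim T_k(\lambda T_k)^{-2}\sup_t\|E(t)\|_{L^2(\R^3)}^2.$$
On the same strip,~\eqref{eq:L4} gives
$$\|n\|_{L^2}\le\|n\|_{L^1}^{1/3}\|n\|_{L^4}^{2/3}\lesssim(T_k|A|)^{1/3}(\kappa^2\theta|A|^2)^{1/6}.$$
The strip thus contributes at most $C\lambda^{-1}T_k^{-1/6}\kappa^{1/3}\theta^{1/6}|A|^{2/3}$. We sum over $k\ge0$.
\end{proof}

The bound on the relative entropy now enters in a second way. Let $\cE$ be the set of labels for which $|X(t)|\to\ii$ and $|\dot X(t)|$ converges as $t\to\ii$. Put
$$e_0(z)=\tfrac12|\dot X(0)|^2,\qquad e_\ii(z)=\lim_{t\to\ii}\tfrac12|\dot X(t)|^2\quad(z\in\cE).$$

\begin{lemma}[Late particles are in equilibrium]\label{lem:late}
Let $A\subset\R^6$ be bounded, let $t_n\to\ii$, and let $A_n$ be the set of labels whose state at time $t_n$ lies in $A$. For every $c>0$,
$$\int_{A_n\cap\cE}|f_0-g(e_\ii)|\,dz+\int_{A_n\cap\{|X(0)|\ge ct_n\}}|f_0-g(e_0)|\,dz\longrightarrow0.$$
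\end{lemma}

\begin{proof}
By~\eqref{eq:transport} and Lemma~\ref{lem:moments},
$$\int\big|f_0(z)-g(|\dot X(t)|^2/2)\big|^2dz=\|f(t)-\fref\|_{L^2}^2\lesssim K.$$
Hence $f_0-g(e_0)\in L^2(\R^6)$ and, by Fatou's lemma, $f_0-g(e_\ii)\in L^2(\cE)$. In each of the two integrals, the domain has measure at most $|A|$, and a given label belongs to it for only finitely many $n$. We conclude by the Cauchy--Schwarz inequality and dominated convergence.
\end{proof}

\section{High-velocity particles}\label{sec:fast}

For $\omega\in C_c^\ii(0,\ii)$ and a radial field $F\in L^2(\R^3)$, define
$$\cA_\omega[F]=\int_\R\int_0^\ii\omega(b)\,\frac br\,F(r)\,db\,d\xi,\qquad r=\sqrt{b^2+\xi^2}.$$
This is the transverse force integrated along a line of impact parameter $b$, averaged over $b$.

\begin{lemma}[Abel inversion]\label{lem:abel}
If $\cA_\omega[F]=0$ for all $\omega$, then $F=0$.
\end{lemma}

\begin{proof}
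The assumption says that $J(b)=\int_b^\ii F(r)(r^2-b^2)^{-1/2}dr$ vanishes for almost every $b$. For $a>0$ we have $\int_a^\ii|F|\,dr<\ii$, and Fubini's theorem gives
$$0=\int_a^\ii\frac{b\,J(b)}{\sqrt{b^2-a^2}}\,db=\frac\pi2\int_a^\ii F(r)\,dr.\qedhere$$
\end{proof}

\begin{proposition}[Limiting fields are static]\label{prop:static}
For all $\omega\in C_c^\ii(0,\ii)$, all $\alpha\in C_c^\ii(\R)$ and every sequence $t_n\to\ii$,
\begin{equation}\label{eq:static}
\lim_{n\to\ii}\int_\R\alpha'(t)\,\cA_\omega[E(t_n+t)]\,dt=0.
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega$ be supported in $[b_0,b_1]\subset(0,\ii)$ and $\alpha$ in $[-s_0,s_0]$. We take a large speed $\lambda$, set
$$T=\lambda^{5/2},$$
and let $n\to\ii$ before $\lambda\to\ii$. Constants may depend on $\alpha$ and $\omega$, but not on $\lambda$ or $n$. Throughout the proof, time is counted from $t_n$.

Consider the particles whose state $(x,v)$ at time $0$ has the form
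$$x=y-sv,\quad y\perp v,\quad b:=|y|\in[b_0,b_1],\quad |s|\le s_0,\quad \sigma:=|v|/\lambda\in[1,2].$$
In these variables, and after integrating out the angles, $dx\,dv=8\pi^2\lambda^4\,b\,\sigma^3\,ds\,db\,d\sigma$. The set $A_n$ of their labels therefore has measure comparable to $\lambda^4$. We denote by $\langle\cdot\rangle$ the average over $A_n$. Under this average, the law of $(s,b,\sigma)$ is comparable to the uniform one.

\medskip
\noindent\emph{Step 1: The trajectories are almost straight for $|t|\le T$.}
Let $X^0(t)=y+(t-s)v$ and $r^0=|X^0|$. Then $r^0(t)\gtrsim1+\lambda|t-s|\gtrsim1+|t|$. As long as $|X-X^0|\le r^0/2$, we have $|E|\lesssim1/r^0$ by~\eqref{eq:pointwise}. Moreover $\int_{-T}^Tdt/r^0\lesssim\lambda^{-1}\log\lambda$. By a continuity argument, for $\lambda$ large and $|t|\le T$,
\begin{equation}\label{eq:straight}
|\dot X(t)-v|\lesssim\frac{\log\lambda}\lambda,\qquad |X(t)-X^0(t)|\le d(t):=C(1+|t|)\frac{\log\lambda}\lambda\le\frac{r^0(t)}2.
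\end{equation}
Define the gain of energy
$$\cG=\Big[\frac{|\dot X|^2}2+V(t,|X|)\Big]_{t=-T}^{t=T}=\int_{-T}^T\partial_tV(t,|X(t)|)\,dt.$$
By~\eqref{eq:straight} and~\eqref{eq:pointwise}, $|\cG|\lesssim\log\lambda$ on $A_n$.

\medskip
\noindent\emph{Step 2: The gain of energy is small.}
By~\eqref{eq:straight}, both $\pm X(\pm T)/T$ and $\dot X(\pm T)$ are equal to $v+o(1)$ as $\lambda\to\ii$. So Proposition~\ref{prop:escape} applies to $A_n$ in both directions of time, with $\theta=1$ and $\ell_0=2b_1\lambda$. It gives
\begin{equation}\label{eq:Z}
\langle\min(1,Z_\pm)\rangle\lesssim\lambda^{-1}T^{-1/6}\lambda^{2/3}\lambda^{-4/3}=\lambda^{-25/12}.
\end{equation}
Call a label good if $Z_+<1$ and $Z_-<1$. The other labels have probability $O(\lambda^{-25/12})$. A good label belongs to $\cE$, and its initial distance to the origin is at least $3\lambda t_n/8$. Its speed stays in $[\lambda/2,3\lambda]$ at all times. Therefore
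$$|\cG|\le|e_\ii-e_0|+C\lambda(Z_++Z_-)+C(\lambda T)^{-1/2},$$
where the last term bounds the values of $V$ at times $\pm T$. Since $g'<0$, we also have
$$|e_\ii-e_0|\le C_\lambda\big(|f_0-g(e_\ii)|+|f_0-g(e_0)|\big).$$
By Lemma~\ref{lem:late}, the integral of the right side over good labels tends to zero as $n\to\ii$, with $\lambda$ fixed. Using~\eqref{eq:Z}, and $|\cG|\lesssim\log\lambda$ for the labels which are not good, we obtain
\begin{equation}\label{eq:gain}
\limsup_{n\to\ii}\,\langle|\cG|\rangle\lesssim\lambda^{-13/12}.
\end{equation}

\medskip
\noindent\emph{Step 3: Replacing the trajectory by a line.}
Let $\cG^0=\int_{-T}^T\partial_tV(t,r^0(t))\,dt$. This is a function of $(s,b,\sigma)$ only. By~\eqref{eq:dtE} and~\eqref{eq:straight},
\begin{equation}\label{eq:replace}
|\cG-\cG^0|\le\int_{-T}^T\int_{|r-r^0(t)|\le d(t)}|\partial_tE(t,r)|\,dr\,dt.
\end{equation}
For fixed $t$ we have $r^0(t)=\sqrt{b^2+\xi^2}$, with $\xi=\lambda\sigma(t-s)$. The pair $(b,\xi)$ has a density $\lesssim\lambda^{-1}(1+|t|)^{-1}$. To see this, use the variable $s$ when $|t|\le2s_0$, and the variable $\sigma$ otherwise. A circle centered at the origin meets the strip $b_0\le b\le b_1$ along arcs of bounded length, so the density of $r^0(t)$ obeys the same bound.

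In~\eqref{eq:replace} we always have $r\ge b_0/2$, and $r\gtrsim\lambda|t|$ when $|t|\ge2s_0$. Hence, by~\eqref{eq:dtE},
$$\langle|\cG-\cG^0|\rangle\lesssim\frac{\log\lambda}{\lambda^2}\Big(1+\int_0^T\frac{dt}{(\lambda t)^{1/2}}\Big)\lesssim\lambda^{-5/4}\log\lambda.$$
Together with~\eqref{eq:gain}, this shows that
$$\Theta_n:=\lambda\int_1^2\!\!\iint\alpha(s)\,\omega'(b)\,\cG^0(s,b,\sigma)\,db\,ds\,\sigma\,d\sigma$$
satisfies
\begin{equation}\label{eq:Theta}
\limsup_{n\to\ii}|\Theta_n|\lesssim\lambda^{-1/12}.
\end{equation}

\medskip
\noindent\emph{Step 4: Computing $\Theta_n$.}
We replace $s$ by $\xi=\lambda\sigma(t-s)$ and integrate by parts in $b$. This gives
$$\Theta_n=\int_1^2\int_{-T}^T\int_\R\alpha\Big(t-\frac\xi{\lambda\sigma}\Big)\,\Gamma(t,\xi)\,d\xi\,dt\,d\sigma,$$
where
$$\Gamma(t,\xi)=\int_0^\ii\omega(b)\,\frac br\,\partial_tE(t,r)\,db,\qquad r=\sqrt{b^2+\xi^2}.$$
The integration by parts has produced the factor $b/r$, which suppresses the long range part of the field. Indeed,~\eqref{eq:dtE} implies
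$$\int_{|\xi|\ge R}|\Gamma(t,\xi)|\,d\xi\lesssim(1+R)^{-3/2}\qquad(R\ge0),$$
uniformly in $t$. Replacing $\alpha(t-\xi/(\lambda\sigma))$ by $\alpha(t)$ thus makes an error of at most
$$\int_\R\int_{-T}^T|\alpha'(t-t')|\int_{|\xi|\ge\lambda|t'|}|\Gamma(t,\xi)|\,d\xi\,dt\,dt'\lesssim\frac1\lambda.$$
Since $\int\Gamma(t,\xi)\,d\xi=\frac d{dt}\cA_\omega[E(t)]$, we conclude that
$$\Theta_n=-\int_\R\alpha'(t)\,\cA_\omega[E(t)]\,dt+O(1/\lambda).$$
The integral on the right is the one in~\eqref{eq:static}, and it does not depend on $\lambda$. The result follows from~\eqref{eq:Theta} by letting $\lambda\to\ii$.
\end{proof}

\section{Stationary states}\label{sec:stationary}

\subsection{Convergence on open orbits}

\begin{proposition}\label{prop:open}
Assume that $t_n\to\ii$ and that $E(t_n+t,r)\to E_*(r)$ locally uniformly on $\R\times(0,\ii)$. Let $V_*(r)=\int_r^\ii E_*$. Then $f(t_n)\to g(|v|^2/2+V_*)$ in $L^1_{\rm loc}(\cU_{V_*})$.
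\end{proposition}

\begin{proof}
Taking $r'=r$ in~\eqref{eq:U} shows that $u\ne0$ on $\cU_{V_*}$. Let $A$ be a compact subset of $\cU_{V_*}\cap\{\pm u>0\}$, and put $H=|v|^2/2+V_*(r)$. There is $\lambda>0$ such that, on $A$,
$$2\big(H-V_*(r')\big)-\ell^2/r'^2\ge2\lambda^2\qquad\text{for all }r'\in[r,\ii].$$
Consider the particles whose state at time $t_n$ is in $A$, and let $r(t)=|X(t_n\pm t)|$. Fix $T\ge1$. Below, $o(1)$ refers to $n\to\ii$ and is uniform on $A$ and for $0\le t\le T$.

As long as $r(t)\ge r(0)$, the particle stays in a fixed compact region away from the origin. The derivative of $|\dot X|^2/2+V_*(|X|)$ is then bounded by $|\dot X||E-E_*|=o(1)$, and so
$$\dot r^2=2\big(H-V_*(r)\big)-\ell^2/r^2+o(1)\ge\lambda^2.$$
Hence $\dot r\ge\lambda$ on $[0,T]$ for large $n$. By~\eqref{eq:pointwise}, $|V_*(r)|+\ell^2/r^2\lesssim(1+t)^{-1/2}$. It follows that $\dot r(T)$, $r(T)/T$ and $|\dot X(t_n\pm T)|$ are all equal to $\sqrt{2H}+O(T^{-1/2})+o(1)$.

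For $T$ large and then $n$ large, Proposition~\ref{prop:escape} applies with $\theta=\lambda/8$. It shows that $Z_\pm<\theta$ outside a set of measure $O(T^{-1/6})$, and that the integral of $Z_\pm$ over the remaining labels is $O(T^{-1/6})$. For the sign $+$, these labels lie in $\cE$ and satisfy
$$|e_\ii-H|\lesssim Z_++T^{-1/2}+o(1).$$
For the sign $-$, they satisfy $|X(0)|\ge3\lambda t_n/8$ and the same inequality with $e_0$ and $Z_-$. Since $g$ is Lipschitz on $[0,\ii)$,~\eqref{eq:transport} and Lemma~\ref{lem:late} yield
$$\limsup_{n\to\ii}\int_A|f(t_n)-g(H)|\,dx\,dv\lesssim T^{-1/6}.$$
It remains to let $T\to\ii$.
\end{proof}

Applying this to a time-independent solution, we find that
\begin{equation}\label{eq:structure}
\phi=g(|v|^2/2+V_\phi)\quad\text{on }\cU_{V_\phi}\quad\text{for every stationary state }\phi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
By Lemmas~\ref{lem:field} and~\ref{lem:time} and the Arzel\`a--Ascoli theorem, a subsequence of $E(t_n+t,r)$ converges locally uniformly on $\R\times(0,\ii)$ to some $E_*(t,r)$. The convergence also holds in $L^p(\R^3)$ for $2<p<15/4$, locally uniformly in $t$. By~\eqref{eq:pointwise} we may pass to the limit in~\eqref{eq:static}. So $\cA_\omega[E_*(t)]$ is constant in time for every $\omega$. By Lemma~\ref{lem:abel}, $E_*$ does not depend on $t$.

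Choose $L_n\to\ii$ so slowly that $\sup_{0\le t\le L_n}\|E(t_n+t)-E_*\|_{L^3}\to0$, and let
$$\phi_n=\frac1{L_n}\int_0^{L_n}f(t_n+t)\,dt.$$
By convexity, $\cF(\phi_n)\le K$. By linearity, $E_{\phi_n}\to E_*$ in $L^3$. Averaging~\eqref{eq:vlasov} gives
\begin{multline*}
v\cdot\nabla_x\phi_n+E_*\cdot\nabla_v\phi_n=\frac{f(t_n)-f(t_n+L_n)}{L_n}\\
+\Div_v\frac1{L_n}\int_0^{L_n}\big(E_*-E(t_n+t)\big)f(t_n+t)\,dt,
\end{multline*}
and the right side tends to zero in the sense of distributions. Let $\phi$ be a weak-$*$ limit point of $(\phi_n)$. By Lemma~\ref{lem:weak}, $\phi\in\cK$, $\cF(\phi)\le K$ and $E_\phi=E_*$. Thus $\phi$ is a stationary state, which proves (1). Statement (2) follows from Proposition~\ref{prop:open} and~\eqref{eq:structure}.
\end{proof}

\subsection{The energy gap}

\begin{proposition}\label{prop:gap}
There is $K_0>0$, depending only on $g$ and $w$, such that $\fref$ is the only stationary state with $\cF\le K_0$.
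\end{proposition}

\begin{proof}
Let $\phi$ be stationary with $K=\cF(\phi)\le1$. Write $V=V_\phi$, $E=E_\phi$ and $h=\phi-\fref$. The constants in this proof depend only on $g$ and $w$. Let
$$\cT(x)=\{v:\ (x,v)\notin\cU_V\}$$
be the set of trapped velocities, and define
$$a(r)=\int_r^\ii|E|\,ds,\qquad a_0(r)=\sup_{s\ge r}|V(s)|\le a(r),$$
$$M(r)=\sup_{r'>r}\frac1{r'-r}\int_r^{r'}s|E(s)|\,ds.$$
The inequalities of Hardy and of Hardy--Littlewood give
\begin{equation}\label{eq:hardy}
\|a\|_{L^2(dr)}+\|M\|_{L^2(dr)}\lesssim\|rE\|_{L^2(dr)}\lesssim\|E\|_{L^2(\R^3)}.
\end{equation}

\medskip
\noindent\emph{Step 1: Volume of the trapped set.}
Let $v_\perp=\ell/r$. For almost every $v\in\cT(x)$, there is $r'\in(r,\ii]$ such that
$$u^2+v_\perp^2\big(1-r^2/r'^2\big)\le2\big(V(r')-V(r)\big).$$
In particular $u^2\le4a_0(r)$. If $r'\ge2r$, then $v_\perp^2\le6a(r)$. If $r'\le2r$, then $1-r^2/r'^2\ge(r'-r)/(2r)$, and so $v_\perp^2\le4M(r)$. Therefore
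\begin{equation}\label{eq:volume}
|\cT(x)|\lesssim a_0(r)^{1/2}\big(a(r)+M(r)\big).
\end{equation}
By~\eqref{eq:pointwise}, $a$ and $M$ are $O(K^{1/2})$ everywhere. For $K$ small we thus have $|V|\le1$, and $\cT(x)$ occupies at most half of the unit ball.

\medskip
\noindent\emph{Step 2: Free particles screen the potential.}
Outside $\cT(x)$ we have $h=g(|v|^2/2+V)-g(|v|^2/2)$ by~\eqref{eq:structure}. So $Vh\le0$ there, and $Vh\le-cV^2$ if in addition $|v|\le1$. In particular $V^2\lesssim\int h^2\,dv\lesssim\eta_\phi$, and $V\in H^1(\R^3)$. As $\varrho_\phi\in L^2+L^{5/3}\subset H^{-1}$, Parseval's formula gives $D(\varrho_\phi)=\int V\varrho_\phi$. Using~\eqref{eq:E-L2}, we deduce
\begin{equation}\label{eq:coercive}
\|V\|_{H^1}^2\lesssim\int_{\R^3}|V(x)|\int_{\cT(x)}|h|\,dv\,dx.
\end{equation}

\medskip
\noindent\emph{Step 3: Conclusion.}
Since $|h|\le1$, H\"older's inequality gives $\int_{\cT(x)}|h|\,dv\lesssim\eta_\phi^{1/3}|\cT(x)|^{2/3}$. By~\eqref{eq:volume}, the right side of~\eqref{eq:coercive} is at most a constant times
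\begin{multline*}
\int_0^\ii|rV|\,(ra_0)^{1/3}(a+M)^{2/3}(r^2\eta_\phi)^{1/3}\,dr\\
\le\|rV\|_{L^3(dr)}\,\|ra_0\|_{L^\ii}^{1/3}\,\|a+M\|_{L^2(dr)}^{2/3}\,K^{1/3}.
\end{multline*}
We have $r^2V(r)^2\le2\int_r^\ii|V||E|s^2\,ds\lesssim\|V\|_{H^1}^2$. Hence $\|ra_0\|_{L^\ii}$ and $\|rV\|_{L^3(dr)}$ are $\lesssim\|V\|_{H^1}$. With~\eqref{eq:hardy}, we arrive at
$$\|V\|_{H^1}^2\le CK^{1/3}\|V\|_{H^1}^2.$$
For $K$ small this forces $V=0$, and then $\phi=\fref$ by~\eqref{eq:structure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:damping}]
We have $K_*\ge K_0>0$ by Proposition~\ref{prop:gap}. If $K<K_*$, the state $\phi$ in Theorem~\ref{thm:relax} is $\fref$ for every sequence of times. So $E(t)\to0$ in $L^p$, and $f(t)\to\fref$ in $L^1_{\rm loc}(\cU_0)$. As $\cU_0$ has full measure and $0\le f\le1$, the convergence holds in $L^1_{\rm loc}(\R^6)$. Large velocities are controlled, uniformly in time, by the last bound of Lemma~\ref{lem:moments}.
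\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:existence}}\label{app:existence}

We approximate the gas by confined gases of finite mass. Let $U\ge0$ be smooth and radial, with $U=0$ for $|x|\le2$ and $U=|x|^2$ for $|x|\ge3$. Let $0\le\chi\le1$ be a smooth radial function, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $(\zeta_n)$ be a sequence of non-negative radial mollifiers. Put $U_n=U(\cdot/n)$, $\chi_n=\chi(\cdot/n)$ and
$$g_n=g(|v|^2/2+U_n),\qquad f_{n,0}=g_n+\chi_n(f_0-\fref).$$
We have $g_n\le\fref$, with equality for $|x|\le2n$. So $0\le f_{n,0}\le1$. By the proof of Lemma~\ref{lem:moments}, $f_{n,0}$ has a finite mass and finite second moments.

Let $f_n$ solve the Vlasov equation with datum $f_{n,0}$ and force $E_n-\nabla U_n$, where
$$E_n=-\nabla w*\zeta_n*\zeta_n*\varrho_n,\qquad \varrho_n=\int(f_n-g_n)\,dv.$$
The interaction is smooth with bounded derivatives, and $\nabla U_n$ is Lipschitz. The classical finite mass theory~\cite{Dobrushin} gives a unique global solution, transported by a measure-preserving flow. It is spherically symmetric by uniqueness, and it conserves both the energy and $\iint S(f_n)$. Since $S'(g_n)=|v|^2/2+U_n$, the quantity
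$$\cF_n=\iint\eta(f_n(t),g_n)\,dx\,dv+\frac12D\big(\zeta_n*\varrho_n(t)\big)$$
is conserved. Evaluating it at $t=0$ and using the convexity of $\eta(\cdot,\fref)$, we get
$$\cF_n\le\cH(f_0)+\tfrac12D(\chi_n\varrho_{f_0}).$$

We claim that $D(\chi_n\varrho_{f_0})\to D(\varrho_{f_0})$. In case (S), $\hat w\lesssim(1+|k|^2)^{-1}$, so $D$ is continuous on $L^2+L^{5/3}$. In case (C), $D$ is the square of the $\dot H^{-1}$ norm, and
$$(1-\chi_n)\varrho_{f_0}=\Div\big((1-\chi_n)E_{f_0}\big)+\nabla\chi_n\cdot E_{f_0}.$$
Both terms are $O(\|E_{f_0}\|_{L^2(|x|\ge n)})$ in $\dot H^{-1}$. For the second one we use the embedding $L^{6/5}\subset\dot H^{-1}$ and the boundedness of $\|\nabla\chi_n\|_{L^3}$. Thus $\limsup\cF_n\le\cF(f_0)$.

Lemma~\ref{lem:moments} applies with $g_n$ in place of $\fref$. Hence the bounds of Lemmas~\ref{lem:field} and~\ref{lem:time} hold for $E_n$, uniformly in $n$. By the equation, $f_n$ is equicontinuous in time for the weak-$*$ topology. Along a subsequence, $f_n(t)\to f(t)$ weakly-$*$ and $E_n(t)\to E(t)$ in $L^3$, locally uniformly in $t$.

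On any given ball, $g_n=\fref$ and $U_n=0$ for large $n$. The proof of Lemma~\ref{lem:weak} therefore shows that $\cF(f(t))\le\cF(f_0)$ and $E(t)=E_{f(t)}$. The strong convergence of $E_n$ lets us pass to the limit in the equation, and $f(0)=f_0$.\qed

\end{document}
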